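\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{theoremi}{Theorem}
\renewcommand{\thetheoremi}{\Alph{theoremi}}
\newtheorem{corollaryi}[theoremi]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem*{question}{Question}
\numberwithin{equation}{section}

\newcommand{\cC}{\mathcal C}
\newcommand{\cB}{\mathcal B}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\E}{\mathbb E}
\newcommand{\e}{\varepsilon}
\newcommand{\id}{\operatorname{id}}
\newcommand{\ctr}{\operatorname{ctr}}
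\newcommand{\oF}{\overline F}
\newcommand{\cstar}{C$^*$}

\title{Automatic McDuff-type properties for actions of\\ amenable tensor categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We prove that every action of an amenable unitary tensor category on a separable simple nuclear $\cZ$-stable \cstar-algebra is equivariantly $\cZ$-stable. The algebra need not be unital, the action need not be outer, and there is no hypothesis on the traces. This extends the recent solution of the equivariant Jiang--Su stability problem from amenable groups to amenable quantum symmetries. We also prove that every action of such a category on a McDuff von Neumann algebra, of any type, has the equivariant McDuff property. It follows that a compact group action absorbs the trivial action on the hyperfinite II$_1$ factor exactly when its crossed product is McDuff. The analogous statement holds for $\cZ$ when the crossed product is simple and nuclear. In place of Rokhlin towers, the proofs use random matrix units and a central limit theorem.
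\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}
\addcontentsline{toc}{section}{Introduction}

An early step in Ocneanu's classification \cite{Ocneanu} shows that an action of a countable amenable group on a McDuff factor absorbs the trivial action on the hyperfinite II$_1$ factor $\cR$. Szab\'o and Wouters \cite{SW24} extended this to amenable actions on arbitrary McDuff von Neumann algebras with separable predual. Their motivation was the \cstar-algebraic counterpart \cite[Conjecture A]{Sz21}, which predicts that every action of a countable amenable group on a separable simple nuclear $\cZ$-stable \cstar-algebra absorbs the trivial action on the Jiang--Su algebra $\cZ$. The purely infinite case was known from \cite{Sz18kp}. For finite algebras, progress long depended on restrictions on the traces \cite{Sato,GHV}, and the general problem was reduced to equivariant property Gamma in \cite{SW25}. The unital stably finite case has now been proved by OpenAI \cite{OpenAI}, and Gardella \cite{Gardella} has extended that theorem to amenable actions of arbitrary countable groups on unital algebras.

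Automorphisms are only the invertible symmetries of an operator algebra. Finite index inclusions, duals of compact group actions, quantum group actions of Kac type and anomalous group actions are all described by actions of unitary tensor categories. For von Neumann algebras, Popa's classification of amenable subfactors \cite{Popa} shows that amenable tensor categories form the natural range of Ocneanu's theory. Classifiable \cstar-algebras also have many such symmetries; see for instance \cite{Kitamura}. Evington, Gir\'on Pacheco and Jones \cite{EGJ} defined equivariant $\cZ$-stability in this setting, characterized it by central sequences, and verified it for a class of AF-actions. Any classification of these symmetries by $K$-theoretic and tracial data first has to address the following.

\begin{question}
Is every action of an amenable unitary tensor category on a separable simple nuclear $\cZ$-stable \cstar-algebra equivariantly $\cZ$-stable?
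\end{question}

Our main result gives a complete answer. All tensor categories in this article have a simple unit and countably many isomorphism classes of objects.

\begin{theoremi}\label{thm:A}
Let $\cC$ be an amenable unitary tensor category and $A$ a separable simple nuclear $\cZ$-stable \cstar-algebra. Then every action of $\cC$ on $A$ is cocycle conjugate to its tensor product with the trivial action on $\cZ$. If $A$ is purely infinite, the same holds with $\mathcal O_\infty$ in place of $\cZ$.
\end{theoremi}

The first part of the proof also gives the von Neumann algebraic statement. Here $M_\omega^{\cC}$ consists of the centralizing sequences on which the action is asymptotically trivial; see Example~\ref{ex:W}.

\begin{theoremi}\label{thm:B}
Let $\cC$ be an amenable unitary tensor category acting on a von Neumann algebra $M$ with separable predual. If $M\cong M\bar\otimes\cR$, then $\cR$ embeds unitally into $M_\omega^{\cC}$.
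\end{theoremi}

For II$_1$ subfactors, this conclusion is Bisch's criterion \cite{Bisch} for splitting off $\cR$. The closest earlier results belong to classification theory and involve injectivity or central freeness \cite{Popa,MT,Tomatsu}. Theorem~\ref{thm:B} assumes neither, and $M$ need not be a factor.

It was pointed out in \cite[Remark 3.6]{SW24} that automatic absorption fails for the circle group, because the crossed product need not be McDuff. By applying our theorems to representation categories, we see that for compact groups this is the only obstruction.

\begin{corollaryi}\label{cor:C}
Let $G$ be a second-countable compact group.
\begin{enumerate}[label=\textup{(\arabic*)},leftmargin=*]
\item An action $\alpha$ of $G$ on a von Neumann algebra $N$ with separable predual is cocycle conjugate to $\alpha\otimes\id_\cR$ if and only if $N\rtimes_\alpha G$ is McDuff.
\item Let $\alpha$ be an action of $G$ on a separable \cstar-algebra $D$ such that $D\rtimes_\alpha G$ is simple and nuclear. Then $\alpha$ is cocycle conjugate to $\alpha\otimes\id_\cZ$ if and only if $D\rtimes_\alpha G$ is $\cZ$-stable.
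\end{enumerate}
\end{corollaryi}

The next consequence applies to finite index extensions with amenable standard invariant, such as those of finite depth. It also applies to crossed products by amenable discrete quantum groups of Kac type.

\begin{corollaryi}\label{cor:D}
Let $A\subseteq B$ be a unital inclusion of separable \cstar-algebras, where $A$ is simple, nuclear and $\cZ$-stable. Suppose that $B$ is generated by the ranges of continuous $A$-bimodule maps $X\to B$, with $X$ in a fixed amenable unitary tensor category of Hilbert $A$-bimodules. Then there is an isomorphism $B\to B\otimes\cZ$ that maps $A$ onto $A\otimes\cZ$.
\end{corollaryi}

Amenability cannot simply be dropped from Theorems~\ref{thm:A} and~\ref{thm:B}, even for groups \cite{Jones,GL}. We do not treat amenable actions of non-amenable categories, so that part of \cite{SW24,Gardella} is not contained in our results. The proofs below do not use \cite{OpenAI,Gardella}, and we make no claim that they differ from those arguments when specialized to groups.

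The main difficulty is that a tensor category does not act on a central sequence algebra by automorphisms. It only induces completely positive maps. These are not multiplicative, and we cannot assume that they carry traces to traces. Section~\ref{sec:prelim} sets up these maps and their F\o lner averages.

In Section~\ref{sec:random} we average a randomly placed copy of $M_2$ inside a large central matrix algebra. The result is almost invariant and almost of order zero, but has small support. We combine many commuting copies of it to obtain random matrix units that work in expectation for every trace. This proves Theorem~\ref{thm:B}. The spectral cut-off in this step is a variant of Connes' version of Namioka's trick \cite{Connes76}.

For \cstar-algebras, one element has to work for all traces at once. We remove the randomness in Section~\ref{sec:gamma} by proving equivariant property Gamma. The use of Gaussian variables to produce almost invariant sets goes back to Connes and Weiss \cite{CW}. Our Gaussian variable is a bilinear expression in commuting copies. Its signs come from Hadamard matrices, as in the randomness extractor of Chor and Goldreich \cite{CG}.

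Section~\ref{sec:SI} passes from traces to the norm. It adapts property (SI) of Matui and Sato \cite{MS}, and its equivariant forms in \cite{Sato,Sz21}, to tensor categories. The remaining main results are deduced in Section~\ref{sec:main}.

\section{Preliminaries}\label{sec:prelim}

We fix a free ultrafilter $\omega$ on $\mathbb N$. By the \emph{$\e$-test} we mean the usual diagonal argument \cite[Lemma A.1]{Kirchberg}: countably many conditions on a bounded sequence can be satisfied exactly in the limit along $\omega$, provided that any finitely many of them can be satisfied approximately.

\subsection{Tensor categories and their actions}

We refer to \cite[Chapter 2]{NT} for unitary tensor categories. Let $I$ be a set of representatives of the irreducible objects of $\cC$, containing the unit $\iota$. We write $(\rho,\sigma)$ for morphism spaces, $d_\rho$ for dimensions and $N_{\rho\sigma}^\kappa$ for fusion coefficients. Define $N_\rho$ on $\ell^2(I)$ by $N_\rho\delta_\sigma=\sum_\kappa N_{\rho\sigma}^\kappa\delta_\kappa$.

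The category is \emph{amenable} if $\|N_\rho\|=d_\rho$ for every object $\rho$; see \cite{HI} and \cite[Section 2.7]{NT}. Let $S\subseteq I$ be finite and $\e>0$. Applying the definition to $\bigoplus_{\rho\in S}(\rho\oplus\bar\rho)$ gives a finitely supported unit vector $\xi\geq0$ with
\begin{equation}\label{eq:amenable}
\langle N_\rho\xi,\xi\rangle\geq(1-\e)d_\rho,\qquad\rho\in S.
\end{equation}

An action of $\cC$ on an operator algebra is a unitary tensor functor into its category of Hilbert bimodules. The central sequence algebras below do not change when we tensor with the compact operators $\cK$, or with $B(\ell^2)$ in the von Neumann case. After this stabilization the bimodules are given by non-degenerate endomorphisms; see \cite{Izumi02} for the \cstar-case. Replacing $\cC$ by an equivalent strict category, we therefore treat objects as endomorphisms and the tensor product as composition. A morphism $v\in(\rho,\sigma)$ is then a multiplier with $v\rho(x)=\sigma(x)v$.

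For each $\rho$ we normalize a standard solution of the conjugate equations to get isometries
\[
r_\rho\in(\iota,\rho\bar\rho),\qquad\bar r_\rho\in(\iota,\bar\rho\rho),\qquad r_\rho^*\rho(\bar r_\rho)=\bar r_\rho^*\bar\rho(r_\rho)=d_\rho^{-1}.
\]
The standard left inverse of $\rho$ is $\phi_\rho(z)=\bar r_\rho^*\bar\rho(z)\bar r_\rho$. It satisfies $\phi_\rho(\rho(x)z\rho(y))=x\phi_\rho(z)y$.

\subsection{Central sequences}

The following definition lets us handle three kinds of central sequence algebras at once.

\begin{definition}
A \emph{$\cC$-system} is a unital \cstar-algebra $\cB$, with an action of $\cC$ by unital endomorphisms, together with unital \cstar-subalgebras $F_\rho$ for $\rho\in\cC$, such that
\begin{enumerate}[label=(\arabic*),leftmargin=*]
\item $F_\rho\cup\rho(F_\sigma)\subseteq F_{\rho\sigma}$, and $vF_\rho w^*\subseteq F_\sigma$ for all $v,w\in(\rho,\sigma)$;
\item $F_\rho$ commutes with $\rho(v)$ for every morphism $v$.
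\end{enumerate}
We put $F=F_\iota$ and $F^\cC=\{x\in F\mid\rho(x)=x\text{ for all }\rho\}$.

A \emph{trace} on the system is a family of positive tracial functionals $\tau_\rho$ on $F_\rho$ such that $\tau_\iota$ is a state and $\tau_\sigma(vzv^*)=\tau_\rho(z)$ for every isometry $v\in(\rho,\sigma)$. We abbreviate $\tau_\iota$ to $\tau$.
\end{definition}

In any system, $E_\rho(z)=r_\rho^*zr_\rho$ is a conditional expectation $F_\rho\to F$, and $\phi_\rho$ also maps $F_\rho$ into $F$. For $z\in F_\rho$ we have $z=d_\rho\,\rho(\bar r_\rho)^*zr_\rho=d_\rho\,r_\rho^*\rho(\bar\rho(z)\bar r_\rho)$. This gives the Pimsner--Popa inequalities
\begin{equation}\label{eq:PP}
z^*z\leq d_\rho^2E_\rho(z^*z),\qquad z^*z\leq d_\rho^2\,\rho(\phi_\rho(z^*z)).
\end{equation}
Define unital completely positive maps on $F$ by $P_\rho=E_\rho\circ\rho=\phi_{\bar\rho}$, that is,
\[
P_\rho(x)=r_\rho^*\rho(x)r_\rho=\phi_{\bar\rho}(x).
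\]
Since $F$ commutes with all morphisms, $P_\rho$ does not depend on the choice of standard solution. Hence $P_\rho P_\sigma=P_{\rho\sigma}$, and $d_\rho P_\rho$ is additive under direct sums. In particular,
\begin{equation}\label{eq:fusion}
d_\rho d_\sigma P_\rho P_\sigma=\sum_{\kappa\in I}N_{\rho\sigma}^\kappa d_\kappa P_\kappa .
\end{equation}
For $x,y\in F$ put $\partial_\rho x=\rho(x)-x\in F_\rho$ and
\[
\Gamma_\rho(x,y)=P_\rho(xy)-P_\rho(x)y-xP_\rho(y)+xy.
\]
Expanding the products shows that
\begin{equation}\label{eq:Gamma}
E_\rho(\partial_\rho x\,\partial_\rho y)=\Gamma_\rho(x,y),\qquad\phi_\rho(\partial_\rho x\,\partial_\rho y)=\Gamma_{\bar\rho}(x,y).
\end{equation}
By \eqref{eq:PP}, we have $x\in F^\cC$ if and only if $\Gamma_\rho(x^*,x)=0$ for all $\rho$.

An \emph{invariant subalgebra} is a separable unital \cstar-subalgebra of $F$ preserved by all $P_\rho$. Every separable subset of $F$ lies in one. A \emph{copy} of an invariant subalgebra $D$ is a unital $*$-homomorphism $\theta\colon D\to F$ that commutes with all $P_\rho$. Copies preserve fixed points. The three systems below have the following property, obtained by passing to a sufficiently fast subsequence.
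\begin{itemize}
\item[(R)] For every invariant subalgebra $D$ and every separable subset of $F$, there is a copy of $D$ that commutes with this subset.
\end{itemize}

\begin{example}\label{ex:W}
Let $\cC$ act on a von Neumann algebra $M$ with separable predual. Each $\rho(M)$ is the range of a faithful normal conditional expectation, so the action extends to the Ocneanu ultrapower $\cB=M^\omega$. Let $F_\rho$ consist of the classes of bounded sequences $(z_n)$ such that
\[
\lim_{n\to\omega}\|[z_n,\varphi\circ\phi_\rho]\|=0\quad\text{for all }\varphi\in M_*.
\]
Then $F$ is the asymptotic centralizer $M_\omega$.

Condition (1) follows from three identities: $\phi_{\rho\sigma}=\phi_\sigma\phi_\rho$, $[\rho(z),\varphi\circ\phi_\rho]=[z,\varphi]\circ\phi_\rho$, and
\[
d_\sigma\phi_\sigma(vx)=d_\rho\phi_\rho(xv),\qquad v\in(\rho,\sigma),\ x\in M.
\]
The last one expresses standardness. For $x\in M$, a sequence in $F_\rho$ asymptotically commutes with both $\varphi\circ\phi_\rho$ and $\rho(x)(\varphi\circ\phi_\rho)=(x\varphi)\circ\phi_\rho$. So $F_\rho$ commutes with $\rho(M)$, which gives (2). The same identities show that a faithful normal state $\varphi$ defines a trace on the system by $\tau_\rho=d_\rho(\varphi\circ\phi_\rho)^\omega$. Each $\tau_\rho$ is faithful.
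\end{example}

\begin{example}\label{ex:C}
Let $\cC$ act on a separable stable \cstar-algebra $A$. Let $B_0=\overline{AA_\omega A}$, where $A_\omega$ is the norm ultrapower. Put $\cB=\cM(B_0)$ and $F_\rho=\cB\cap\rho(A)'$. Then $F$ is Kirchberg's central sequence algebra $F(A)=(A_\omega\cap A')/(A_\omega\cap A^\perp)$; see \cite[Proposition 1.9]{Kirchberg}. In terms of bimodules, $F(A)^\cC$ consists of the central sequences that asymptotically commute with every vector in every bimodule of the action.
\end{example}

\begin{theorem}[\cite{EGJ}]\label{thm:EGJ}
Let $\mathcal D$ be a strongly self-absorbing \cstar-algebra. An action of $\cC$ on a separable \cstar-algebra $A$ is cocycle conjugate to its tensor product with the trivial action on $\mathcal D$ if and only if $\mathcal D$ embeds unitally into $F(A)^\cC$.
\end{theorem}

\begin{example}\label{ex:tr}
In Example~\ref{ex:C}, suppose that $A$ is simple and has a non-zero densely defined lower semicontinuous trace. Let $\mathcal P$ be its Pedersen ideal, and fix a non-zero $a\in\mathcal P_+$. Let $K$ be the compact set of such traces that take the value $1$ at $a$.

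A sequence $(\tau_n)$ in $K$ determines a lower semicontinuous limit trace $\tau^\omega$ on $A_\omega$; see \cite[Section 2]{Sz21}. It is densely defined on $B_0$, and
\[
\tau^\omega(b^{1/2}xb^{1/2})=\lim_{n\to\omega}\tau_n(b^{1/2}x_nb^{1/2}),\qquad b\in\mathcal P_+,\ x=(x_n)\in A_\omega.
\]
The formula $\tau_\rho(z)=\tau^\omega(\rho(a)z)$ defines a trace on the system. Let $T$ be the convex set of these traces, and put
\[
L_\rho=\sup_{\tau\in T}\tau_\rho(1)<\infty,\qquad\|z\|_{p,\rho}=\sup_{\tau\in T}\tau_\rho(|z|^p)^{1/p},\qquad\|\cdot\|_p=\|\cdot\|_{p,\iota}.
\]
We need two observations.
\begin{enumerate}[label=(\roman*),leftmargin=*]
\item For non-zero $b,b'\in\mathcal P_+$ there is a constant $C$ such that $\tau^\omega(\rho(b)z)\leq C\tau^\omega(\rho(b')z)$ for all $\rho$, all positive $z\in F_\rho$ and all limit traces. Indeed, simplicity gives $b\leq\sum_ic_i^*b'c_i$ for finitely many $c_i\in A$.
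\item The trace $\tau^\omega\circ\rho$ is a multiple of a limit trace, with factor at most $L_\rho$.
\end{enumerate}
Let $\cJ$ be the ideal of all $z\in\cB$ with $\tau^\omega(b^*z^*zb)=0$ for all $b\in B_0$ and all limit traces. By (i), $\cJ\cap F_\rho$ is the null space of $\|\cdot\|_{2,\rho}$. By (ii), $\rho(\cJ)\subseteq\cJ$. Thus the images $\oF_\rho$ of $F_\rho$ in $\cB/\cJ$ form a $\cC$-system, and the traces in $T$ descend to it. In this system the copies in (R) can be chosen to preserve $\|\cdot\|_1$, and we always choose them so.

If $A$ is $\cZ$-stable, then $\cZ$ embeds unitally into $F$. The $\e$-test then shows that $\oF$ contains every matrix algebra unitally.
\end{example}

\begin{lemma}\label{lem:norms}
In Example~\ref{ex:tr}, let $z\in\oF_\rho$ be positive. Then $\|z\|_{1,\rho}$, $\|E_\rho(z)\|_1$ and $\|\phi_\rho(z)\|_1$ agree up to multiplicative constants that are independent of $z$.
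\end{lemma}
\begin{proof}
We have $r_\rho ar_\rho^*\leq\rho\bar\rho(a)$ and $\bar r_\rho a\bar r_\rho^*\leq\bar\rho\rho(a)$. Therefore
\[
\tau(E_\rho(z))\leq\tau^\omega(\rho(\bar\rho(a))z),\qquad\tau(\phi_\rho(z))\leq(\tau^\omega\circ\bar\rho)(\rho(a)z).
\]
By (i) and (ii), both are at most a constant times $\|z\|_{1,\rho}$. For positive $x\in\oF$, (i) and (ii) also bound $\|x\|_{1,\rho}$ and $\|\rho(x)\|_{1,\rho}$ by a constant times $\|x\|_1$. The reverse inequalities now follow from \eqref{eq:PP}.
\end{proof}

\subsection{F\o lner averages}

\begin{lemma}\label{lem:Folner}
Consider a $\cC$-system with $\cC$ amenable. Let $S\subseteq I$ be finite and $\e>0$. There is a convex combination $\Phi$ of the maps $P_\sigma$ with the following properties.
\begin{enumerate}[label=\textup{(\arabic*)},leftmargin=*]
\item For each $\rho\in S$ there are completely positive maps $\Theta_\rho^\pm\colon F\to F_\rho$ such that $\partial_\rho\circ\Phi=\Theta_\rho^+-\Theta_\rho^-$, and $\Theta_\rho=\Theta_\rho^++\Theta_\rho^-$ satisfies $\Theta_\rho(1)\leq\e$.
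\item There are an object $\pi$ and an isometry $\Omega\in(\iota,\pi\bar\pi)$ with $\Phi(x)=\Omega^*\pi(x)\Omega$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $\rho,\sigma,\kappa\in I$, let $(v_i)$ be an orthonormal basis of $(\kappa,\rho\sigma)$ consisting of isometries. Put
\[
w_i=v_i^*\rho(r_\sigma)\in(\rho,\kappa\bar\sigma),\qquad K_{\sigma\kappa}(x)=d_\sigma^2\sum_iw_i^*\kappa(x)w_i\in F_\rho .
\]
Taking categorical traces gives $w_i^*w_j=\delta_{ij}d_\kappa/(d_\rho d_\sigma)$. Hence $K_{\sigma\kappa}(1)$ is the scalar $\nu(\sigma,\kappa)=d_\sigma d_\kappa N_{\rho\sigma}^\kappa/d_\rho$. We claim that
\begin{equation}\label{eq:slide}
\sum_\kappa K_{\sigma\kappa}(x)=d_\sigma^2\,\rho(P_\sigma(x)),\qquad\sum_\sigma K_{\sigma\kappa}(x)=d_\kappa^2P_\kappa(x).
\end{equation}
The first formula follows by decomposing $\rho\sigma$ into irreducibles.

For the second, put $u_i=\bar r_\kappa^*\bar\kappa(w_i)\in(\bar\kappa\rho,\bar\sigma)$. The conjugate equations give $w_i=d_\kappa\kappa(u_i)r_\kappa$. Taking categorical traces again gives $u_iu_j^*=\phi_\kappa(w_iw_j^*)=\delta_{ij}d_\sigma^{-2}$. By Frobenius reciprocity, the isometries $d_\sigma u_i^*$ form a basis of $(\bar\sigma,\bar\kappa\rho)$. Thus $\sum_{\sigma,i}d_\sigma^2u_i^*u_i=1$. Since $x$ commutes with each $u_i$,
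\[
\sum_\sigma K_{\sigma\kappa}(x)=d_\kappa^2\,r_\kappa^*\,\kappa\Big(x\sum_{\sigma,i}d_\sigma^2u_i^*u_i\Big)r_\kappa=d_\kappa^2P_\kappa(x).
\]

Take $\xi$ as in \eqref{eq:amenable}, with tolerance $\e^2/8$. Set $f(\sigma)=\xi(\sigma)^2/d_\sigma^2$ and $\Phi=\sum_\sigma\xi(\sigma)^2P_\sigma$. By \eqref{eq:slide},
\[
\partial_\rho\Phi(x)=\sum_{\sigma,\kappa}(f(\sigma)-f(\kappa))K_{\sigma\kappa}(x).
\]
Define $\Theta_\rho^\pm$ by separating the positive and negative coefficients. The marginals of $\nu$ are $d_\sigma^2$ and $d_\kappa^2$. So the Cauchy--Schwarz inequality gives
\[
\Theta_\rho(1)=\sum_{\sigma,\kappa}\nu(\sigma,\kappa)|f(\sigma)-f(\kappa)|\leq2\big(2-2d_\rho^{-1}\langle N_\rho\xi,\xi\rangle\big)^{1/2}\leq\e .
\]
For (2), let $\pi$ be the direct sum of the objects in the support of $\xi$. Take decomposing isometries $v_\sigma\in(\sigma,\pi)$ and $\bar v_\sigma\in(\bar\sigma,\bar\pi)$, and put $\Omega=\sum_\sigma\xi(\sigma)v_\sigma\sigma(\bar v_\sigma)r_\sigma$.
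\end{proof}

We record two consequences. By (1) and the Powers--St\o rmer inequality, every trace satisfies
\begin{equation}\label{eq:PS}
\tau_\rho\big(|\partial_\rho(\Phi(x)^{1/2})|^2\big)\leq\tau_\rho(\Theta_\rho(x)),\qquad x\in F_+,\ \rho\in S.
\end{equation}
In the setting of (2), we write $\gamma=\pi\bar\pi$ and $Q=\Omega\Omega^*$. The map $x\mapsto\Omega x\Omega^*$ is an isomorphism
\begin{equation}\label{eq:corner}
F\cong QF_\gamma Q,\quad\text{which takes $\tau$ to $\tau_\gamma$ and $\Phi(x)$ to $Q\pi(x)Q$.}
\end{equation}

\section{Random matrix units}\label{sec:random}

For a contraction $X$, put
\[
\Delta(X)=|X^2|^2+(1-X^*X-XX^*)^2 .
\]
This vanishes exactly when $X$ is the off-diagonal matrix unit of a unital copy of $M_2$.

\begin{prop}\label{prop:random}
Let $\cC$ be amenable. Consider a $\cC$-system with property \textup{(R)} such that $F$ contains every matrix algebra unitally. Let $T$ be a set of traces with $L_\rho=\sup_{\tau\in T}\tau_\rho(1)<\infty$ for all $\rho$. Given a finite set $S\subseteq I$ and $\delta>0$, there is a random contraction $X\in F$, taking finitely many values, such that
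\[
\E\,\tau(\Delta(X))\leq\delta\quad\text{and}\quad\E\,\tau_\rho(|\partial_\rho X|^2)\leq\delta\qquad\text{for all }\tau\in T,\ \rho\in S.
\]
\end{prop}
\begin{proof}
We use parameters $\eta\in(0,\frac12)$, $\ell\in\mathbb N$, $\e>0$ and $n\geq2$, to be chosen in this order. The letter $C$ denotes constants that depend only on $\eta$. Within this proof, $\|\cdot\|_1$ and $\|\cdot\|_2$ refer to the single trace under consideration.

Choose Lipschitz functions $g,h\colon[0,\infty)\to[0,1]$ such that $g=0$ on $[0,1]$, $g=1$ on $[1+\eta,\infty)$, $h=0$ on $[0,1-\eta]$, and $h=1$ on $[1,\infty)$. For $t>0$ put
\[
g_t(s)=g(s/t),\qquad h_t(s)=h(s/t),\qquad k_t(s)=g_t(s)s^{-1/2}.
\]
Then $\int_0^\infty k_t(s)^2\,dt\leq1$, and for $s,s'\geq0$ we have
\begin{equation}\label{eq:scalar}
\int_0^\infty\Big(|h_t(s)-h_t(s')|^2+s\,|k_t(s)-k_t(s')|^2\Big)dt\leq C\big(\sqrt s-\sqrt{s'}\big)^2 .
\end{equation}
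To see this for $h$, assume $s'\leq s$. The integrand vanishes for $t\geq2s$, which settles the case $s'\leq s/2$. In the other case it also vanishes for $t\leq s/4$, and it is at most $C(s-s')^2/t^2$. The same estimate holds for $g$. The one for $k$ then follows from
\[
\sqrt s\,|k_t(s)-k_t(s')|\leq|g_t(s)-g_t(s')|+k_t(s')\big|\sqrt s-\sqrt{s'}\big|.
\]

Let $\Phi$ be given by Lemma~\ref{lem:Folner} for $S$ and $\e$, and fix a unital copy $M_n\subseteq F$. Let $(e_{ij})_{i,j=1}^2$ be the upper left $2\times2$ matrix units, conjugated by a Haar random unitary in $M_n$. Put $e=e_{11}+e_{22}$. Choose $t\in(0,2]$ uniformly and independently, and define
\[
y=\Phi(e),\qquad H=h_t(y),\qquad Z=k_t(y)\,\Phi(e_{12})\,k_t(y).
\]
The map $k_t(y)\Phi(\cdot)k_t(y)$ is completely positive and contractive on $eM_ne$, so $\|Z\|\leq1$. Also $HZ=ZH=Z$. Since $\E\,y=2/n$, and $h_t(s)=0$ for $t\geq s/(1-\eta)$, we have the operator inequality
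\begin{equation}\label{eq:H}
\E\,(1-H)^2\geq1-\frac1{(1-\eta)n}.
\end{equation}

\emph{Step 1: Almost invariance.} We show that, for $\rho\in S$ and $\tau\in T$,
\begin{equation}\label{eq:step1}
\E\,\tau_\rho\big(|\partial_\rho Z|+|\partial_\rho H|\big)\leq CL_\rho\sqrt\e/n .
\end{equation}
We work in the von Neumann algebra generated by $F_\rho$ in the GNS representation of $\tau_\rho$, and write $\tilde x=\rho(x)$.

By polarization, $e_{12}=\frac12\sum_{j=0}^3i^jp_j$ for rank one projections $p_j\leq e$ with $\E\,p_j=1/n$. Put $y_j=\Phi(p_j)\leq y$ and $c_j=k_t(y)y_j^{1/2}$. The $c_j$ are contractions, $Z=\frac12\sum_ji^jc_jc_j^*$, and
\[
\|\tilde c_j-c_j\|_2\leq\|k_t(\tilde y)(\tilde y_j^{1/2}-y_j^{1/2})\|_2+\|(k_t(\tilde y)-k_t(y))y^{1/2}\|_2 .
\]
Left multiplication by $\tilde y$ commutes with right multiplication by $y$ on $L^2(\tau_\rho)$. Integrate \eqref{eq:scalar} against their joint spectral measure at the vector $1$. Together with $\int k_t(\tilde y)^2dt\leq1$, this gives
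\[
\int_0^2\big(\|\tilde Z-Z\|_2^2+\|\tilde H-H\|_2^2\big)dt\leq C\Big(\|\tilde y^{1/2}-y^{1/2}\|_2^2+\sum_j\|\tilde y_j^{1/2}-y_j^{1/2}\|_2^2\Big).
\]
By \eqref{eq:PS}, the expectation of the right side is at most $C\tau_\rho(\Theta_\rho(1))/n\leq CL_\rho\e/n$.

The left supports of $\tilde Z-Z$ and $\tilde H-H$ lie under $q=1_{[t/2,\infty)}(y)\vee1_{[t/2,\infty)}(\tilde y)$. Moreover $\E\,\tau_\rho(q)\leq\E\,\tau_\rho(y+\tilde y)\leq4L_\rho/n$. Now \eqref{eq:step1} follows from the Cauchy--Schwarz inequality.

\emph{Step 2: The relations.} We show that, uniformly in $\tau\in T$,
\begin{equation}\label{eq:step2}
\E\,\tau(|Z^2|^2)=O(n^{-3/2}),\qquad\E\,\tau(Z^*Z)\geq\frac1{2(1+\eta)n}-O(n^{-5/4}).
\end{equation}
Here the implied constants may depend on $\eta$ and $\Phi$.

Use \eqref{eq:corner}, and identify $M_n$ with $\pi(M_n)\subseteq F_\gamma$. Then $y=QeQ$. Since $k_t(QeQ)Qe=Qk_t(eQe)$, we have
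\[
Z=We_{12}W^*,\qquad W=Qk_t(eQe),\qquad m:=W^*W=g_t(eQe)^2.
\]
Therefore $\|Z^2\|_2\leq\|e_{12}me_{12}\|_2$ and $\tau(Z^*Z)=\tau_\gamma(e_{21}me_{12}m)$.

Let $b\in F_\gamma\cap M_n'$ be the average of the conjugates of $Q$ by the unitaries of $M_n$. Then $0\leq b\leq1$ and $\tau_\gamma(b)=\tau_\gamma(Q)=1$. The operator $x\mapsto\E(exe)$ on $L^2(M_n)$ is positive, commutes with unitary conjugation, and has trace $4$. So it acts on the traceless matrices by a scalar that is at most $4/(n^2-1)$. Writing $F_\gamma=M_n\otimes(F_\gamma\cap M_n')$, we conclude that
\[
\E\,\|eQe-eb\|_2^2\leq\frac4{n^2-1}\|Q-b\|_2^2\leq\frac{4L_\gamma}{n^2-1}.
\]
Put $m_0=g_t(eb)^2=e\,g_t(b)^2$. A Lipschitz function of self-adjoint elements is Lipschitz in the $2$-norm with the same constant, so $\|m-m_0\|_2\leq Ct^{-1}\|eQe-eb\|_2$. We also have $\|m-m_0\|_2^2\leq\tau_\gamma(e)\leq2L_\gamma/n$. Hence
\[
\E\,\|m-m_0\|_2^2\leq CL_\gamma\int_0^2\min\Big(\frac1{t^2n^2},\frac1n\Big)dt=O(n^{-3/2}).
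\]
Since $m-m_0$ is supported under $e$, it follows that $\E\,\|m-m_0\|_1=O(n^{-5/4})$. Finally, $e_{12}m_0e_{12}=0$ and
\[
\E\,\tau_\gamma(e_{21}m_0e_{12}m_0)=\frac1{2n}\int_0^2\tau_\gamma(g_t(b)^4)\,dt\geq\frac{\tau_\gamma(b)}{2(1+\eta)n}.
\]
This proves \eqref{eq:step2}.

\emph{Step 3: Combining copies.} By (R), take $\ell n$ commuting copies of an invariant subalgebra that contains $M_n$. Carry out the construction in each copy with independent random choices. This gives pairs $(Z_j,H_j)$ for $j\leq\ell n$. Put
\[
X=\sum_jZ_j\prod_{i<j}(1-H_i).
\]
Since $(1-H_j)Z_j=Z_j(1-H_j)=0$, the summands lie in mutually orthogonal hereditary subalgebras. Thus $\|X\|\leq1$ and
\[
\E\,\tau(|X^2|^2)\leq\sum_j\E\,\tau(|Z_j^2|^2)\longrightarrow0\qquad(n\to\infty).
\]
By independence, \eqref{eq:H} and \eqref{eq:step2},
\begin{align*}
\E\,\tau(X^*X)&\geq\sum_{j=1}^{\ell n}\Big(1-\frac1{(1-\eta)n}\Big)^{j-1}\E\,\tau(Z_j^*Z_j)\\
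&\geq\frac{1-\eta}{2(1+\eta)}\big(1-\exp(-\ell)\big)-o(1).
\end{align*}
Every contraction satisfies $\tau(\Delta(X))\leq1-2\tau(X^*X)+3\tau(|X^2|^2)$. Applying the Leibniz rule repeatedly to $X=Z_1+(1-H_1)(Z_2+(1-H_2)(\cdots))$, we get from \eqref{eq:step1} that
\[
\E\,\tau_\rho(|\partial_\rho X|^2)\leq2\sum_j\E\,\tau_\rho\big(|\partial_\rho Z_j|+|\partial_\rho H_j|\big)\leq CL_\rho\ell\sqrt\e .
\]
Choose $\eta$ small and $\ell$ large, then $\e$ small, and then $n$ large. Both required estimates then hold with $\delta/2$. The element $X$ depends norm-continuously on the random parameters. We may therefore approximate it in expected norm by a random contraction with finitely many values.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Since $M$ is McDuff, $M_\omega$ contains every matrix algebra unitally. Apply Proposition~\ref{prop:random} to Example~\ref{ex:W}, with $T$ consisting of the trace given by one faithful normal state. The quantities in the proposition are non-negative. So some value of $X$ satisfies
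\[
\tau(\Delta(X))+\sum_{\rho\in S}\tau_\rho(|\partial_\rho X|^2)\leq(1+|S|)\delta.
\]
The $\e$-test yields a unital embedding $M_2\to M_\omega^\cC$. By (R) there are infinitely many such embeddings with commuting ranges. Their ranges generate a copy of $\cR$ in the finite von Neumann algebra $M_\omega^\cC$.
\end{proof}

\section{Equivariant property Gamma}\label{sec:gamma}

Throughout this section $\cC$ is amenable, $A$ is $\cZ$-stable, and we work in the system $(\oF_\rho)$ of Example~\ref{ex:tr}. Nuclearity is not needed yet.

An element $x$ of a subalgebra $D\subseteq\oF$ is \emph{centered in $D$} if it is a finite sum of commutators of elements of $D$. In that case $\tau(xc)=0$ for every trace $\tau$ on $\oF$ and every $c$ that commutes with $D$.

\begin{lemma}\label{lem:vector}
Let $S\subseteq I$ be finite and $\e>0$. There are self-adjoint elements $x_1,\dots,x_n$, centered in $\oF$, such that
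\[
\sum_\mu x_\mu^2\leq4,\qquad\Big\|1-\sum_\mu x_\mu^2\Big\|_1\leq\e,\qquad\Big\|\sum_\mu\Gamma_\rho(x_\mu,x_\mu)\Big\|_1\leq\e\quad(\rho\in S).
\]
\end{lemma}
\begin{proof}
Take $\Phi$ from Lemma~\ref{lem:Folner} with a tolerance $\e'>0$. Let $p_1,\dots,p_n$ be the diagonal matrix units of a unital copy $M_n\subseteq\oF$, and put $y_\mu=\Phi(p_\mu)^{1/2}$. Then $\sum_\mu y_\mu^2=1$. By \eqref{eq:PS}, we have $\sum_\mu\tau_\rho(|\partial_\rho y_\mu|^2)\leq\e'L_\rho$. In view of \eqref{eq:Gamma} and Lemma~\ref{lem:norms}, we can fix $\e'$, independently of $n$, so that $\|\sum_\mu\Gamma_\rho(y_\mu,y_\mu)\|_1\leq\e/4$ for $\rho\in S$.

We now center the $y_\mu$ by a small perturbation. Let $\overline T$ be the pointwise closure of $T$. It is a compact convex set of traces on the system. For $\tau\in\overline T$, let $N$ be the von Neumann algebra generated by $\oF_\gamma$ in the GNS representation of $\tau_\gamma$, and let $\ctr$ be its center-valued trace. By \eqref{eq:corner}, the von Neumann algebra of $(\oF,\tau)$ is $QNQ$. Its center-valued trace is $\ctr_Q(x)=\ctr(Q)^{-1}\ctr(x)Q$.

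The support of $y_\mu=(Q\pi(p_\mu)Q)^{1/2}$ is subequivalent to $\pi(p_\mu)$. The Cauchy--Schwarz inequality therefore gives $\ctr(y_\mu)^2\leq\frac1n\ctr(y_\mu^2)$. Summing over $\mu$, we find
\[
\sum_\mu\tau\big(\ctr_Q(y_\mu)^2\big)=\sum_\mu\tau_\gamma\big(\ctr(Q)^{-1}\ctr(y_\mu)^2\big)\leq\frac{L_\gamma}n .
\]
Let $\mathcal V$ be the convex hull of the inner automorphisms of $\oF$. In $L^2(\tau)^n$, the vector of least norm in the closure of $\{(\Psi(y_\mu))_\mu\mid\Psi\in\mathcal V\}$ is $(\ctr_Q(y_\mu))_\mu$. The expression $\sum_\mu\tau(\Psi(y_\mu)^2)$ is convex in $\Psi$, and it is continuous and affine in $\tau$. By the minimax theorem there is a single $\Psi\in\mathcal V$ for which the elements $c_\mu=\Psi(y_\mu)$ satisfy $\|\sum_\mu c_\mu^2\|_1\leq2L_\gamma/n$. The Kadison--Schwarz inequality also gives $\sum_\mu c_\mu^2\leq1$.

The elements $x_\mu=y_\mu-c_\mu$ are centered in $\oF$. They satisfy $\sum_\mu x_\mu^2\leq4$ and $\|1-\sum_\mu x_\mu^2\|_1\leq3(2L_\gamma/n)^{1/2}$. Moreover
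\[
\Gamma_\rho(x_\mu,x_\mu)\leq2\Gamma_\rho(y_\mu,y_\mu)+4P_\rho(c_\mu^2)+4c_\mu^2 .
\]
By Lemma~\ref{lem:norms}, $P_\rho$ is bounded for $\|\cdot\|_1$ on positive elements. So it suffices to take $n$ large.
\end{proof}

We have no control over $n$ in terms of $\e$. The next task is thus to merge the $x_\mu$ into one element with no loss depending on $n$. The following estimate handles the errors that arise because $\tau\circ P_\rho$ is not known to be tracial.

\begin{lemma}\label{lem:drift}
Let $B,\tilde B\subseteq\oF$ be commuting invariant subalgebras. Let $b_1,\dots,b_N$ be contractions that are centered in mutually commuting subalgebras of $B$, and let $c_1,\dots,c_N\in\tilde B$ be contractions. Then
\[
\Big\|\sum_jP_\rho(b_j)c_j\Big\|_2\leq C_\rho\sqrt N,
\]
where $C_\rho$ depends only on $\rho$.
\end{lemma}
\begin{proof}
The sum equals $E_\rho(z)$ for $z=\sum_j\rho(b_j)c_j$. We have $\|E_\rho(z)\|_2^2\leq\|E_\rho(z^*z)\|_1$ and $\|z^*z\|_{1,\rho}=\|zz^*\|_{1,\rho}$. By Lemma~\ref{lem:norms} it is therefore enough to show $\|\phi_\rho(zz^*)\|_1\leq N$. Now
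\[
\phi_\rho(zz^*)=\sum_{i,j}b_iP_{\bar\rho}(c_ic_j^*)b_j^* .
\]
The middle factors lie in $\tilde B$, so the terms with $i\neq j$ have trace zero.
\end{proof}

\begin{lemma}\label{lem:Gauss}
There are self-adjoint elements $Y_i\in\oF$, $i\in\mathbb N$, with the following properties.
\begin{enumerate}[label=\textup{(\arabic*)},leftmargin=*]
\item $\|\partial_\rho Y_i\|_{2,\rho}\to0$ for every $\rho\in I$.
\item Let $(\tau_i')$ be tracial states on $\oF$ such that $\tau_i'\leq C\tau_i$ for some constant $C$ and some $\tau_i\in T$. Then the law of $Y_i$ under $\tau_i'$ converges to the standard Gaussian law.
\end{enumerate}
\end{lemma}
\begin{proof}
Fix $\e>0$ and a finite set $S\subseteq I$ closed under conjugation. Take $x_1,\dots,x_n$ from Lemma~\ref{lem:vector}, and an invariant subalgebra $D$ in which they are centered.

Let $\mathbb F$ be a field of characteristic two with $m$ elements, where $m$ is so large that $16n^4m^{-1/2}\leq\e$ and $m\geq n^2$. Choose distinct elements $\lambda_{\mu\nu}\in\mathbb F$ for $1\leq\mu,\nu\leq n$, and a non-trivial additive character $\chi\colon\mathbb F\to\{\pm1\}$. For $\lambda\neq0$, the matrix $(\chi(\lambda kl))_{k,l\in\mathbb F}$ has orthogonal rows and hence norm $\sqrt m$. Consequently, for any elements $U_k^{\mu\mu'}$ and $V_l^{\nu\nu'}$ of a \cstar-algebra with $\|U_k^{\mu\mu'}\|\,\|V_l^{\nu\nu'}\|\leq16$ for all indices,
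\begin{multline}\label{eq:Hadamard}
\Big\|\frac1{m^2}\sum_{k,l}\ \sum_{\mu,\nu,\mu',\nu'}\chi(\lambda_{\mu\nu}kl)\chi(\lambda_{\mu'\nu'}kl)\,U_k^{\mu\mu'}V_l^{\nu\nu'}\\
-\Big(\frac1m\sum_{k,\mu}U_k^{\mu\mu}\Big)\Big(\frac1m\sum_{l,\nu}V_l^{\nu\nu}\Big)\Big\|\leq\e .
\end{multline}
Indeed, each choice of $(\mu,\nu)\neq(\mu',\nu')$ contributes at most $16m^{-1/2}$.

Let $N$ be large. Below, the constants in $O(\cdot)$ may depend on everything chosen so far, but not on $N$. By (R), take mutually commuting copies $D_{jk}$ of $D$, for $j\leq N$ and $k\in\mathbb F$. Write $x_{jk\mu}\in D_{jk}$ for the image of $x_\mu$. Let $B$ be an invariant subalgebra containing all $D_{jk}$. Let $\tilde B$ be a copy of $B$ that commutes with $B$, and write $\tilde x_{jl\nu}\in\tilde D_{jl}$ for the images in $\tilde B$. Define
\[
w_j=\frac1m\sum_{k,l,\mu,\nu}\chi(\lambda_{\mu\nu}kl)\,x_{jk\mu}\,\tilde x_{jl\nu},\qquad Y=\frac1{\sqrt N}\sum_{j=1}^Nw_j .
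\]
The $w_j$ are self-adjoint and bounded independently of $N$. They are centered in the mutually commuting algebras $D^{(j)}=\mathrm C^*(D_{jk},\tilde D_{jl}\mid k,l\in\mathbb F)$.

\emph{The variance.} Expand $w_j^2$, using primed indices for the second factor. By \eqref{eq:Hadamard}, the sum of the terms with $k=k'$ and $l=l'$ is within $\e$ in norm of
\[
\Big(\frac1m\sum_{k,\mu}x_{jk\mu}^2\Big)\Big(\frac1m\sum_{l,\nu}\tilde x_{jl\nu}^2\Big).
\]
This product is within $5\e$ of $1$ in $\|\cdot\|_1$. The remaining terms are centered in $D^{(j)}$. For different $j$ they are therefore orthogonal with respect to every trace. Hence
\begin{equation}\label{eq:variance}
\Big\|1-\frac1N\sum_jw_j^2\Big\|_1\leq6\e+O(N^{-1/2}).
\end{equation}

\emph{Almost invariance.} For $\rho\in S$ write $\partial_\rho Y=R_1+R_2$, where
\begin{align*}
R_1&=\frac1{m\sqrt N}\sum\chi(\lambda_{\mu\nu}kl)\,(\partial_\rho x_{jk\mu})\,\tilde x_{jl\nu},\\
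R_2&=\frac1{m\sqrt N}\sum\chi(\lambda_{\mu\nu}kl)\,\rho(x_{jk\mu})\,(\partial_\rho\tilde x_{jl\nu}).
\end{align*}
By \eqref{eq:Gamma}, for $\tau\in T$ we have
\[
\tau(E_\rho(R_1^*R_1))=\frac1{m^2N}\sum\chi(\lambda_{\mu\nu}kl)\chi(\lambda_{\mu'\nu'}k'l')\,\tau\big(\Gamma_\rho(x_{jk\mu},x_{j'k'\mu'})\,\tilde x_{jl\nu}\tilde x_{j'l'\nu'}\big).
\]
The values of $\Gamma_\rho$ here lie in $B$. Since $\tilde x_{jl\nu}$ is centered in $\tilde D_{jl}$, only terms with $(j,l)=(j',l')$ contribute.

By \eqref{eq:Hadamard} and Lemma~\ref{lem:vector}, the terms with $k=k'$ contribute at most $4\e+\e$ in total. If $k\neq k'$, then three of the four summands of $\Gamma_\rho$ have a factor that is centered in a subalgebra commuting with all other factors. They contribute zero, and what remains is
\[
\tau\big(P_\rho(x_{jk\mu}x_{jk'\mu'})\,\tilde x_{jl\nu}\tilde x_{jl\nu'}\big).
\]
Fix all indices except $j$. By Lemma~\ref{lem:drift}, the average of this expression over $j$ is $O(N^{-1/2})$. We conclude that
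\[
\|E_\rho(R_1^*R_1)\|_1\leq5\e+O(N^{-1/2}).
\]
For $R_2$ we use $\phi_\rho$ in place of $E_\rho$. By \eqref{eq:Gamma},
\[
\phi_\rho(R_2R_2^*)=\frac1{m^2N}\sum\chi(\lambda_{\mu\nu}kl)\chi(\lambda_{\mu'\nu'}k'l')\,x_{jk\mu}\,\Gamma_{\bar\rho}(\tilde x_{jl\nu},\tilde x_{j'l'\nu'})\,x_{j'k'\mu'} .
\]
This has the same form, with $\bar\rho$ in place of $\rho$ and with $B$ and $\tilde B$ exchanged. So it obeys the same bound. Lemma~\ref{lem:norms} now gives
\begin{equation}\label{eq:energy}
\|\partial_\rho Y\|_{2,\rho}^2\leq C_\rho\e+O(N^{-1/2}),
\end{equation}
where $C_\rho$ depends only on $\rho$.

\emph{The limit.} Let $\e\to0$ and let $S$ increase to $I$ along a sequence. At each stage choose $N$ so large that $\max_j\|w_j\|/\sqrt N$ and the error terms in \eqref{eq:variance} and \eqref{eq:energy} are at most $\e$. The resulting sequence $(Y_i)$ satisfies (1).

Under any tracial state, the commuting elements $w_j/\sqrt N$ form a martingale difference sequence. Their norms tend to zero uniformly. Under $\tau_i'$, the sum of their squares tends to $1$ in probability by \eqref{eq:variance}. These are the hypotheses of the martingale central limit theorem \cite[Theorem 2.3]{McLeish}, which gives (2).
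\end{proof}

\begin{prop}\label{prop:Gamma}
Let $D\subseteq\oF$ be a separable \cstar-subalgebra and $(t_1,\dots,t_r)$ a probability vector. There are projections $q_1,\dots,q_r\in\oF^\cC\cap D'$ with sum $1$ such that
\[
\tau(q_jc)=t_j\tau(c)\qquad\text{for all }c\in D,\ \tau\in T.
\]
\end{prop}
\begin{proof}
Partition $\mathbb R$ into intervals of Gaussian measure $t_1,\dots,t_r$. Let $f_1,\dots,f_r$ be a Lipschitz partition of unity that agrees with their indicator functions outside a set of small Gaussian measure. By Lemma~\ref{lem:Gauss}, for large $i$ the elements $f_j(Y_i)$ are approximate projections in $\|\cdot\|_2$, and $\|\partial_\rho f_j(Y_i)\|_{2,\rho}\to0$.

For a positive contraction $c\in A$, the functional $\tau^\omega(a^{1/2}ca^{1/2}\,\cdot\,)$ is a trace on $\oF$ dominated by $\tau$. Lemma~\ref{lem:Gauss}(2) therefore shows that
\[
\tau^\omega\big(a^{1/2}ca^{1/2}f_j(Y_i)\big)\approx t_j\,\tau^\omega(a^{1/2}ca^{1/2})
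\]
for large $i$, uniformly over all limit traces.

By the $\e$-test, there are projections $q_j\in\oF^\cC$ with sum $1$ whose representing sequences satisfy
\[
\lim_{n\to\omega}\ \sup_{\sigma\in K}\big|\sigma\big(a^{1/2}ca^{1/2}(q_{j,n}-t_j)\big)\big|=0,\qquad c\in A.
\]
Finally, pass to a subsequence that is sufficiently fast relative to representing sequences of a countable dense subset of $D$.
\end{proof}

\begin{theorem}\label{thm:tracial}
There is a unital embedding $M_2\to\oF^\cC$. It lifts to a completely positive contractive order zero map $M_2\to F(A)^\cC$.
\end{theorem}
\begin{proof}
Fix a finite set $S\subseteq I$ and $\delta>0$, and put $\Delta_S(X)=\Delta(X)+\sum_{\rho\in S}\Gamma_\rho(X^*,X)$. Apply Proposition~\ref{prop:random} with a sufficiently small tolerance, and apply Lemma~\ref{lem:norms} to the positive elements $\E\,|\partial_\rho X|^2$. This gives contractions $X_1,\dots,X_r\in\oF$ and a probability vector $(t_j)$ such that $\sum_jt_j\tau(\Delta_S(X_j))\leq\delta$ for all $\tau\in T$.

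Apply Proposition~\ref{prop:Gamma} to an invariant subalgebra containing the $X_j$, and put $X=\sum_jq_jX_j$. The $q_j$ are fixed and commute with this subalgebra. So $X$ is a contraction with $\Delta_S(X)=\sum_jq_j\Delta_S(X_j)$, and hence $\|\Delta_S(X)\|_1\leq\delta$. The $\e$-test gives the required embedding.

The quotient map $F(A)^\cC\to\oF^\cC$ is surjective. Indeed, if $x\in F(A)$ lifts a fixed element, then so does every average $\Phi(x)$. By Lemma~\ref{lem:Folner}, we can make $\|\partial_\rho\Phi(x)\|$ arbitrarily small for finitely many $\rho$, and the $\e$-test gives a fixed lift. The last assertion now follows from projectivity of the cone over $M_2$.
\end{proof}

\section{Equivariant property (SI)}\label{sec:SI}

We first need a version of Kishimoto's theorem on outer automorphisms \cite{Kishimoto} for endomorphisms. Results of this kind are due to Izumi \cite{Izumi02,Izumi24}. We give a direct proof in the generality needed here, without claiming priority for the statement.

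\begin{lemma}\label{lem:Kishimoto}
Let $A$ be separable, simple and non-elementary. Let $\sigma$ be a non-degenerate endomorphism of $A$ that has a conjugate. Suppose that no non-zero $v\in\cM(A)$ satisfies $vb=\sigma(b)v$ for all $b\in A$. For $y\in A$ and a hereditary subalgebra $C\subseteq A$, put
\[
\mu(C)=\sup\{\|xy\sigma(x)\|\mid x\in C_+,\ \|x\|\leq1\}.
\]
Then every non-zero hereditary subalgebra $C_0$ contains non-zero hereditary subalgebras $C$ with $\mu(C)$ arbitrarily small.
\end{lemma}
\begin{proof}
Suppose that the infimum $\delta$ of these values is positive. Represent $A$ irreducibly on a Hilbert space $\mathcal H$, so that $A\cap\cK(\mathcal H)=0$. Let $V$ be the Hilbert space of all $v\in B(\mathcal H)$ with $vb=\sigma(b)v$ for $b\in A$. An orthonormal basis $(v_j)$ of $V$ consists of isometries with orthogonal ranges. As in \eqref{eq:PP}, we have $v_jv_j^*\leq d_\sigma^2r_\sigma^*v_jv_j^*r_\sigma$. The operators $r_\sigma^*v_jv_j^*r_\sigma$ are scalars with sum at most $1$, so $V$ is finite-dimensional.

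Given $\e>0$, choose $C\subseteq C_0$ with $\mu(C)^2\leq\delta^2+\e^2$. Let $P$ and $P'$ be the projections onto $\overline{C\mathcal H}$ and $\overline{\sigma(C)\mathcal H}$. Then $\|P'y^*P\|\leq\mu(C)$ and $P'v_j=v_jP$. For a unit vector $\zeta\in P\mathcal H$, put
\[
c(\zeta)=\sum_j\langle y^*\zeta,v_j\zeta\rangle v_j\in V.
\]
Thus $c(\zeta)\zeta$ is the orthogonal projection of $P'y^*\zeta$ onto $V\zeta$.

We claim that $\|c(\zeta)\|\geq\delta$. Let $p\in A^{**}$ be the support of the pure state given by $\zeta$. By \cite{AAP}, there are positive contractions $x_n\in C$ with $x_nx_{n+1}=x_{n+1}$ that decrease to $p$. The definition of $\delta$ gives $\|x_my\sigma(x_n)\|\geq\delta$ for all $m$ and $n$. Letting $m\to\infty$ and applying Dini's argument on the quasi-state space, we get
\[
\|\sigma(x_n)y^*\zeta\|=\|py\sigma(x_n)\|\geq\delta.
\]
The operators $\sigma(x_n)$ decrease strongly to the projection onto $V\zeta$. This proves the claim. It follows that
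\[
\delta^2\leq\|c(\zeta)\|^2\leq\delta^2+\e^2,\qquad\|P'y^*\zeta-c(\zeta)\zeta\|\leq\e .
\]

Let $W\subseteq V$ be the set of limits of $c(\zeta_n)$ along weakly null sequences of unit vectors in $P\mathcal H$. It is non-empty because $P\mathcal H$ is infinite-dimensional. It is closed under midpoints: given two such sequences, normalize $\zeta_n+\zeta'_{m(n)}$ for a rapidly increasing $m(n)$. By the parallelogram law, $W$ has diameter at most $2\e$. Hence, for $v_\e\in W$, the operator $P'y^*P-v_\e P$ has essential norm at most $3\e$.

By simplicity, every positive contraction $b\in A$ is a limit of finite sums $\sum_ib_i^*b_i$ with $b_i\in\overline{CA}$. For such a sum,
\[
\sum_i\sigma(b_i)^*y^*b_i-v_\e\sum_ib_i^*b_i=\sum_i\sigma(b_i)^*(P'y^*P-v_\e P)b_i .
\]
So $v_\e b$ has distance at most $3\e$ from $A+\cK(\mathcal H)$.

Let $v\in V$ be a cluster point of the $v_\e$ as $\e\to0$. Then $v^*v=\delta^2$ and $vA\subseteq A+\cK(\mathcal H)$. Since $\sigma$ is non-degenerate, also $Av\subseteq A+\cK(\mathcal H)$. The image of $v$ in the Calkin algebra thus defines a non-zero multiplier of $A$ that intertwines $\id_A$ and $\sigma$. This is a contradiction.
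\end{proof}

For the rest of this section, $A$ is separable, simple, nuclear, stable and $\cZ$-stable, and we use the system of Example~\ref{ex:C}. By \cite{Rordam} and exactness, there are two cases. Either $A$ is purely infinite, or we are in the setting of Example~\ref{ex:tr} and $A$ has strict comparison with respect to $K$.

We call a pair of positive contractions $e,f\in F(A)$ \emph{admissible} in the following situations. In the purely infinite case, we require $e=f=1$. In the other case, we require that $e\in\cJ$ and that the image of $f$ in $\oF$ is a projection with $\inf_{\tau\in T}\tau(f)>0$.

We assume that the action is \emph{full}, meaning that $(\rho,\sigma)$ consists of all intertwiners in $\cM(A)$. The proof of Theorem~\ref{thm:A} reduces to this case.

\begin{lemma}\label{lem:SI}
For every admissible pair $(e,f)$ there is $s\in F(A)$ with $s^*s=e$, $fs=s$ and
\begin{equation}\label{eq:free}
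s^*y\,\sigma(s)=0\qquad\text{for all }y\in\cM(A),\ \sigma\in I\setminus\{\iota\}.
\end{equation}
\end{lemma}
\begin{proof}
We follow the construction of \cite{MS}, with a suitably chosen pure state. Repeated use of Lemma~\ref{lem:Kishimoto} gives positive elements $x_n\in A$ of norm one such that $x_nx_{n+1}=x_{n+1}$ and $\|x_ny\sigma(x_n)\|\to0$ for all $y\in A$ and $\sigma\in I\setminus\{\iota\}$. Let $\lambda$ be a pure state with $\lambda(x_n)=1$ for all $n$. Consider elements of the form $x_{n+1}x'x_{n+1}$, where $x'$ excises $\lambda$ and $\lambda(x')=1$; see \cite{AAP}. These provide positive elements $x$ of norm one such that
\begin{equation}\label{eq:excise}
xyx\approx\lambda(y)x^2,\qquad xy\sigma(x)\approx0,
\end{equation}
to any precision, for any finitely many $y\in A$ and $\sigma\in I\setminus\{\iota\}$.

Fix a finite set $\mathcal G\subseteq A$. There are finitely many $c_i,d_i\in A$ such that the map
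\[
\Lambda(y)=\sum_{i,j}\lambda(d_i^*yd_j)\,c_i^*c_j,\qquad y\in A^\sim,
\]
is contractive and as close to the identity on $\mathcal G$ as we wish. This is the approximation used in \cite[Section 3]{MS}. To obtain it, use nuclearity to factor the identity approximately through a matrix algebra. Then use Glimm's lemma and Kadison transitivity to approximate a finite multiple of the first map by a compression of the GNS representation of $\lambda$.

Lift $e$ and $f$ to positive contractions $(e_n)$ and $(f_n)$ in $A_\omega\cap A'$, denoted by the same letters. Fix $x$ as in \eqref{eq:excise}, a small $\eta>0$, and a positive contraction $b$ in the Pedersen ideal with $bc_i\approx c_i$ for all $i$. Let $g\colon[0,1]\to[0,1]$ be continuous, equal to $0$ on $[0,1-2\eta]$ and to $1$ on $[1-\eta,1]$. We claim that, for $n$ in some member of $\omega$,
\begin{equation}\label{eq:compare}
(b^{1/2}e_nb^{1/2}-\eta)_+\precsim g(x^{1/2}f_nx^{1/2}).
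\end{equation}
In the purely infinite case this holds because the right side is non-zero.

In the other case, the rank of the left side tends to zero uniformly on $K$, since $e\in\cJ$. Choose a continuous $g_0\colon[0,1]\to[0,1]$ supported in $[1-\eta/2,1]$ with $g_0(1)=1$. Then $g(xf)\geq g_0(x)g_0(f)$. By observation (i) in Example~\ref{ex:tr}, there is $c>0$ with
\[
\tau^\omega(g(xf))\geq c\,\tau(g_0(f))=c\,\tau(f)
\]
for all limit traces. So the rank of the right side of \eqref{eq:compare} is bounded below uniformly on $K$, and strict comparison proves the claim.

By \eqref{eq:compare}, there is $t\in A_\omega$ with $t^*t=(be-2\eta)_+$ and $\|(1-xf)t\|\leq2\eta$. Since $x$ and $f$ commute, also $\|xt-t\|\leq2\eta$ and $\|ft-t\|\leq2\eta$. Put $s=\sum_id_itc_i$. Choosing $x$, $b$ and $\eta$ after the $c_i$ and $d_i$, we obtain from \eqref{eq:excise} that
\[
fs\approx s,\qquad s^*ys\approx\Lambda(y)e\quad(y\in\mathcal G\cup\{1\}),\qquad s^*y\sigma(s)\approx0\quad(y\in\mathcal G),
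\]
for any prescribed finitely many $\sigma\neq\iota$.

The $\e$-test now gives $s\in A_\omega$ with $fs=s$, $s^*s\leq e$, $s^*ys=ye$ and $s^*y\sigma(s)=0$ for all $y\in A$ and $\sigma\neq\iota$. Then
\[
|ys-sy|^2=y^*s^*sy-y^*ye\leq0,
\]
so $s$ commutes with $A$. Its class in $F(A)$ satisfies $s^*s=e$, and \eqref{eq:free} extends from $A$ to $\cM(A)$ by strict continuity.
\end{proof}

\begin{theorem}\label{thm:SI}
Suppose in addition that $\cC$ is amenable. For every admissible pair $e,f\in F(A)^\cC$ there is $u\in F(A)^\cC$ with $u^*u=e$ and $fu=u$. If $A$ is purely infinite, then $F(A)^\cC$ contains two isometries with orthogonal ranges.
\end{theorem}
\begin{proof}
Take $s$ from Lemma~\ref{lem:SI} and put $s_\sigma=d_\sigma P_\sigma(s)$ for $\sigma\in I$. We claim that
\begin{equation}\label{eq:orth}
s_\sigma^*s_\kappa=\delta_{\sigma\kappa}\,e .
\end{equation}
For $y\in\cM(A)$, the conjugate equations give
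\[
\sigma(s)^*y\,\kappa(s)=d_\sigma\,\sigma\big(s^*\bar r_\sigma^*\,\bar\sigma(y)\,\bar\sigma\kappa(s)\big)r_\sigma .
\]
Decompose $\bar\sigma\kappa$ into irreducibles. By \eqref{eq:free}, only the unit object contributes. It occurs only when $\sigma=\kappa$, and then it occurs once, with isometry $\bar r_\sigma$. In that case the right side equals $\sigma(\phi_\sigma(y)s^*s)$. Now take $y=r_\sigma r_\kappa^*$. Since $\phi_\sigma(r_\sigma r_\sigma^*)=d_\sigma^{-2}$ and $\sigma(e)=e$, we obtain \eqref{eq:orth}.

Let $\xi$ be as in \eqref{eq:amenable}, and put $u=\sum_\sigma\xi(\sigma)s_\sigma$. Then $u^*u=e$. Since $f$ is fixed, also $fu=u$. By \eqref{eq:fusion}, $P_\rho(u)=d_\rho^{-1}\sum_\kappa(N_\rho\xi)(\kappa)s_\kappa$. For $\rho\in S$ it follows that
\[
\Gamma_\rho(u^*,u)=2\big(1-d_\rho^{-1}\langle N_\rho\xi,\xi\rangle\big)e\leq2\e .
\]
Thus $\|\partial_\rho u\|^2\leq2d_\rho^2\e$ by \eqref{eq:PP}. The $\e$-test proves the first assertion.

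If $A$ is purely infinite, then it is $\mathcal O_\infty$-stable \cite{KP}. So $F(A)$ contains isometries $t_1,t_2$ with orthogonal ranges. Apply the construction to $st_1$ and $st_2$, where $e=f=1$. We have $(st_i)^*y\sigma(st_j)=0$ for all $i,j$ and all $\sigma\neq\iota$. The computation for \eqref{eq:orth} then shows that the resulting almost invariant elements satisfy $u_i^*u_j=\delta_{ij}$. The $\e$-test finishes the proof.
\end{proof}

\section{The main results}\label{sec:main}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
By Theorem~\ref{thm:EGJ}, we have to embed $\cZ$, respectively $\mathcal O_\infty$, unitally into $F(A)^\cC$. We may assume that $A$ is stable.

We first reduce to full actions. Let $\cC'$ be the full tensor category of endomorphisms of $A$ obtained from the image of $\cC$ by adding all subobjects. Since $A$ is simple and stable, this is a unitary tensor category with countably many irreducibles \cite{Izumi02}. It has the same fixed points in $F(A)$ as $\cC$.

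For $\rho\in\cC$, the norm $\|N_\rho\|^2$ is the exponential growth rate of $\dim(\iota,(\rho\bar\rho)^n)$. These dimensions can only increase in $\cC'$. Therefore
\[
d_\rho^{\cC}=\|N_\rho^{\cC}\|\leq\|N_\rho^{\cC'}\|\leq d_\rho^{\cC'}\leq d_\rho^{\cC}.
\]
The equality $\|N_\rho^{\cC'}\|=d_\rho^{\cC'}$ passes to subobjects, because dimension is additive and always dominates this norm. So $\cC'$ is amenable, and we replace $\cC$ by $\cC'$.

If $A$ is purely infinite, the two isometries from Theorem~\ref{thm:SI} give a unital copy of $\mathcal O_\infty$ in $F(A)^\cC$, and hence one of $\cZ$.

Otherwise, let $\psi\colon M_2\to F(A)^\cC$ be the order zero map from Theorem~\ref{thm:tracial}. The pair $e=1-\psi(1)$, $f=\psi(e_{11})$ is admissible. Theorem~\ref{thm:SI} gives $u\in F(A)^\cC$ with
\[
u^*u=1-\psi(1),\qquad\psi(e_{11})u=u .
\]
By \cite[Proposition 5.1]{RW}, these relations yield a unital $*$-homomorphism from the dimension drop algebra $Z_{2,3}$ to $F(A)^\cC$. By (R), there is also one from $Z_{2,3}^{\otimes\infty}$. The latter algebra contains $\cZ$ unitally by \cite{DT}.
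\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:C}]
The conditions are necessary because cocycle conjugate actions have isomorphic crossed products.

For the converse in (2), let $\mathcal H=L^2(G)\otimes\ell^2$. Equip $\tilde D=D\otimes\cK(\mathcal H)$ with the action $\alpha\otimes\operatorname{Ad}(\lambda\otimes1)$, where $\lambda$ is the regular representation. Its fixed point algebra $A$ is isomorphic to $(D\rtimes_\alpha G)\otimes\cK$.

Let $\pi$ be a finite-dimensional representation of $G$. By Fell absorption, there are isometries $\psi_1,\dots,\psi_{\dim\pi}\in B(\mathcal H)$ that transform according to $\pi$ and satisfy $\sum_i\psi_i\psi_i^*=1$. The endomorphisms $\rho_\pi(x)=\sum_i\psi_ix\psi_i^*$ define an action on $A$ of the category $\operatorname{Rep}(G)$, which is amenable \cite[Section 2.7]{NT}. As $\pi$ varies, the elements $b\psi_i$ with $b\in A$ span a dense subspace of $\tilde D$.

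If $(x_n)$ represents an element of $F(A)^{\operatorname{Rep}(G)}$, then
\[
b\psi_ix_n=b\rho_\pi(x_n)\psi_i\approx bx_n\psi_i\approx x_nb\psi_i .
\]
So $(x_n)$ is a central sequence in $\tilde D$ that consists of $G$-fixed elements. Compression by an invariant rank one projection on $\mathcal H$ identifies $F(\tilde D)$ with $F(D)$. Theorem~\ref{thm:A} therefore gives a unital copy of $\cZ$ in $F(D)$ represented by sequences in $D^G$. By the equivariant McDuff theorem of \cite{Sz18ssa}, such a copy implies that $\alpha$ is cocycle conjugate to $\alpha\otimes\id_\cZ$.

For (1), repeat this construction with $\tilde N=N\bar\otimes B(\mathcal H)$ and $M=\tilde N^G$. A sequence in $M_\omega^{\operatorname{Rep}(G)}$ asymptotically commutes with $M$ and with all $\psi_i$, and hence with $\tilde N$. It also asymptotically commutes with a faithful normal $G$-invariant state on $\tilde N$. So it is centralizing in $\tilde N$; see \cite[Remark 1.2]{SW24}. After compression, Theorem~\ref{thm:B} gives a unital copy of $\cR$ in $N_\omega$ represented by sequences in $N^G$. Such sequences are equicontinuous and fixed. Hence \cite[Theorem C]{SW24}, applied to the trivial action on $\cR$, shows that $\alpha$ is cocycle conjugate to $\alpha\otimes\id_\cR$.
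\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:D}]
Let $\cC$ be the given category. A sequence in $F(A)^\cC$ asymptotically commutes with every vector in every $X\in\cC$, and hence with a generating subset of $B$. By Theorem~\ref{thm:A}, there is a unital embedding $\cZ\to A_\omega\cap B'$. This is equivalent to the asserted splitting of the inclusion \cite{Sarkowicz}.
\end{proof}

\addcontentsline{toc}{section}{References}
\begin{thebibliography}{99}\small

\bibitem{AAP} C.~A. Akemann, J.~Anderson, G.~K. Pedersen: Excising states of \cstar-algebras. \emph{Canad. J. Math.} 38 (1986).

\bibitem{Bisch} D.~Bisch: On the existence of central sequences in subfactors. \emph{Trans. Amer. Math. Soc.} 321 (1990).

\bibitem{CG} B.~Chor, O.~Goldreich: Unbiased bits from sources of weak randomness and probabilistic communication complexity. \emph{SIAM J. Comput.} 17 (1988).

\bibitem{Connes76} A.~Connes: Classification of injective factors. \emph{Ann. of Math.} 104 (1976).

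\bibitem{CW} A.~Connes, B.~Weiss: Property T and asymptotically invariant sequences. \emph{Israel J. Math.} 37 (1980).

\bibitem{DT} M.~Dadarlat, A.~S. Toms: $\cZ$-stability and infinite tensor powers of \cstar-algebras. \emph{Adv. Math.} 220 (2009).

\bibitem{EGJ} S.~Evington, S.~Gir\'on Pacheco, C.~Jones: Equivariant $\mathcal D$-stability for actions of tensor categories. \emph{J. Operator Theory} 95 (2026), 505--518.

\bibitem{Gardella} E.~Gardella: Equivariant $\cZ$-stability for amenable actions. arXiv:2611.00995.

\bibitem{GHV} E.~Gardella, I.~Hirshberg, A.~Vaccaro: Strongly outer actions of amenable groups on $\cZ$-stable nuclear \cstar-algebras. \emph{J. Math. Pures Appl.} 162 (2022), 76--123.

\bibitem{GL} E.~Gardella, M.~Lupini: Group amenability and actions on $\cZ$-stable \cstar-algebras. \emph{Adv. Math.} 389 (2021).

\bibitem{HI} F.~Hiai, M.~Izumi: Amenability and strong amenability for fusion algebras with applications to subfactor theory. \emph{Internat. J. Math.} 9 (1998).

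\bibitem{Izumi02} M.~Izumi: Inclusions of simple \cstar-algebras. \emph{J. Reine Angew. Math.} 547 (2002).

\bibitem{Izumi24} M.~Izumi: Minimal compact group actions on \cstar-algebras with simple fixed point algebras. Preprint (2024).

\bibitem{Jones} V.~F.~R. Jones: A converse to Ocneanu's theorem. \emph{J. Operator Theory} 10 (1983).

\bibitem{Kirchberg} E.~Kirchberg: Central sequences in \cstar-algebras and strongly purely infinite algebras. In \emph{Operator Algebras: The Abel Symposium 2004}, Springer (2006).

\bibitem{KP} E.~Kirchberg, N.~C. Phillips: Embedding of exact \cstar-algebras in the Cuntz algebra $\mathcal O_2$. \emph{J. Reine Angew. Math.} 525 (2000).

\bibitem{Kishimoto} A.~Kishimoto: Outer automorphisms and reduced crossed products of simple \cstar-algebras. \emph{Comm. Math. Phys.} 81 (1981).

\bibitem{Kitamura} K.~Kitamura: Classifiable \cstar-algebras have quantum symmetries. arXiv:2609.16999.

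\bibitem{MT} T.~Masuda, R.~Tomatsu: Classification of minimal actions of a compact Kac algebra with amenable dual. \emph{Comm. Math. Phys.} 274 (2007).

\bibitem{MS} H.~Matui, Y.~Sato: Strict comparison and $\cZ$-absorption of nuclear \cstar-algebras. \emph{Acta Math.} 209 (2012).

\bibitem{McLeish} D.~L. McLeish: Dependent central limit theorems and invariance principles. \emph{Ann. Probab.} 2 (1974).

\bibitem{NT} S.~Neshveyev, L.~Tuset: \emph{Compact quantum groups and their representation categories}. Soc. Math. France (2013).

\bibitem{Ocneanu} A.~Ocneanu: \emph{Actions of discrete amenable groups on von Neumann algebras}. Lecture Notes in Math. 1138, Springer (1985).

\bibitem{OpenAI} OpenAI: Equivariant Jiang--Su stability for amenable actions in the unital stably finite case. Preprint (October 2026), \texttt{github.com/openai/math}.

\bibitem{Popa} S.~Popa: Classification of amenable subfactors of type II. \emph{Acta Math.} 172 (1994).

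\bibitem{Rordam} M.~R\o rdam: The stable and the real rank of $\cZ$-absorbing \cstar-algebras. \emph{Internat. J. Math.} 15 (2004).

\bibitem{RW} M.~R\o rdam, W.~Winter: The Jiang--Su algebra revisited. \emph{J. Reine Angew. Math.} 642 (2010).

\bibitem{Sarkowicz} P.~Sarkowicz: Tensorially absorbing inclusions of \cstar-algebras. \emph{Canad. J. Math.} 77 (2025).

\bibitem{Sato} Y.~Sato: Actions of amenable groups and crossed products of $\cZ$-absorbing \cstar-algebras. \emph{Adv. Stud. Pure Math.} 80 (2019).

\bibitem{Sz18kp} G.~Szab\'o: Equivariant Kirchberg--Phillips-type absorption for amenable group actions. \emph{Comm. Math. Phys.} 361 (2018).

\bibitem{Sz18ssa} G.~Szab\'o: Strongly self-absorbing \cstar-dynamical systems. \emph{Trans. Amer. Math. Soc.} 370 (2018).

\bibitem{Sz21} G.~Szab\'o: Equivariant property (SI) revisited. \emph{Anal. PDE} 14 (2021), 1199--1232.

\bibitem{SW24} G.~Szab\'o, L.~Wouters: Dynamical McDuff-type properties for group actions on von Neumann algebras. \emph{J. Inst. Math. Jussieu} 23 (2024).

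\bibitem{SW25} G.~Szab\'o, L.~Wouters: Equivariant property Gamma and the tracial local-to-global principle for \cstar-dynamics. \emph{Anal. PDE} 18 (2025), 1385--1432.

\bibitem{Tomatsu} R.~Tomatsu: Centrally free actions of amenable \cstar-tensor categories on von Neumann algebras. \emph{Comm. Math. Phys.} 383 (2021).

\end{thebibliography}
\end{document}
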